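\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\nul}{\operatorname{null}}
\newcommand{\Tr}{\operatorname{Tr}}
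\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\SL}{\operatorname{SL}}
\title[The Atiyah conjecture for graphs of groups]{Rational affiliated operators and the Atiyah conjecture for graphs of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\cH$ be the smallest class of groups that contains the locally indicable groups and is closed under finite extensions, directed unions and graphs of groups.
We prove that, within $\cH$, the strong Atiyah conjecture over $\C$ passes from the vertex groups of a graph of groups to its fundamental group, with no condition on the edge groups.
The conjecture follows for Higman's group, for cocompact lattices in products of trees, including the simple groups of Burger and Mozes, and for $\SL_2(\Q)$.
The proof rests on a rationality criterion of Kronecker type: an operator affiliated with a subgroup is rational over the ambient group only if it is rational over the subgroup.
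We also identify the division ring of rational operators of an amalgam with Cohn's field coproduct.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Noncommutative versions of Kronecker's rationality theorem \cite{Kro81} grew out of the action of a free group on its Cayley tree.
Connes \cite[Section~IV.5]{Con94} attached to this action an operator whose commutators with the group algebra have finite rank, and conjectured that this property characterizes rational elements.
Duchamp and Reutenauer \cite{DR97} confirmed the conjecture, Linnell \cite{Lin00} passed to affiliated operators, and Miyagawa \cite{Miy22} treated semicircular systems.
Yin \cite{Yin26} has recently given rationality criteria for every tuple that generates the free field in the sense of Mai, Speicher and Yin \cite{MSY23}.
The structural fact behind these criteria is that the rational operators form a division ring.
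For free groups this is Linnell's proof \cite{Lin93} of the strong Atiyah conjecture, which uses the same commutators.

We study actions on trees with infinite edge stabilizers.
The commutators then have finite rank only over the von Neumann algebra of an edge group.
Dimensions over this algebra are arbitrary real numbers, so Linnell's integrality argument no longer applies.

For groups with bounded torsion, the strong Atiyah conjecture is known for extensions of free groups by elementary amenable groups \cite{Lin93}, for various residually amenable groups \cite{Sch00,FL06,Jai19}, for virtually compact special groups \cite{Sch14}, and for locally indicable groups \cite{JL20}.
S\'anchez-Peralta \cite{San24} showed that it is preserved by graphs of groups with \emph{finite} edge groups.
For infinite edge groups, Fisher and S\'anchez-Peralta \cite{FS23} used graphs of division rings to embed group algebras into abstract division rings.
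Such an embedding does not by itself determine von Neumann ranks.
Our results allow arbitrary edge groups, and they apply to groups that have no proper subgroup of finite index.

\subsection{Graphs of groups}

For a discrete group $G$, let $L(G)$ be the group von Neumann algebra and let $L^0(G)$ be the $*$-algebra of operators affiliated with it.
We write $\Tr$ for the canonical trace on $M_n(L(G))$, normalized by $\Tr1=n$.
The \emph{rank} $\rk T$ of a matrix $T$ over $L^0(G)$ is the trace of its range projection.
For $H\leq G$ we regard $L^0(H)$ as a subalgebra of $L^0(G)$; this inclusion preserves ranks.

\begin{definition}\label{def:atiyah}
The \emph{rank group} $\Lambda(G)$ is the subgroup of $\mathbb R$ generated by the ranks of all matrices over $\C G$.
Suppose that the orders of the finite subgroups of $G$ have a finite least common multiple $\lcm(G)$.
The group $G$ satisfies the \emph{strong Atiyah conjecture} if
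\[
 \Lambda(G)\subseteq\frac1{\lcm(G)}\Z.
\]
\end{definition}

The $L^2$-Betti numbers of free cocompact $G$-CW complexes lie in $\Lambda(G)$; see \cite[Chapter~10]{Luc02}.
Since $\Z\subseteq\Lambda(G)$, the rank group is discrete exactly when it equals $\frac1m\Z$ for some $m\geq1$.
Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

\begin{definition}\label{def:class}
Let $\cH$ be the smallest class of groups that contains every locally indicable group and contains a group $G$ whenever
\begin{enumerate}
\item $G$ has a subgroup of finite index in $\cH$, or
\item $G$ is a directed union of groups in $\cH$, or
\item $G$ is the fundamental group of a graph of groups with vertex groups in $\cH$.
\end{enumerate}
\end{definition}

The class $\cH$ contains all virtually special groups.
An extension with quotient $\Z$ is an HNN extension, so $\cH$ also contains all elementary amenable groups, by \cite[Lemma~3.1]{KLM88}.
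Our first main result computes the rank group of a graph of groups.

\begin{theorem}\label{thm:main}
Let $G$ be the fundamental group of a graph of groups whose vertex groups $G_v$ belong to $\cH$ and have discrete rank groups.
Then
\[
 \Lambda(G)=\sum_v\Lambda(G_v).
\]
In particular, suppose that $\lcm(G)<\infty$ and that every vertex group belongs to $\cH$ and satisfies the strong Atiyah conjecture.
Then $G$ satisfies the strong Atiyah conjecture.
\end{theorem}

The graph may be infinite, and the edge groups are arbitrary.
Since $G$ belongs to $\cH$ again, the theorem can be iterated.

\begin{corollary}\label{cor:hierarchy}
Let $\cH_0$ be the smallest class of groups that contains the locally indicable groups and the elementary amenable groups and is closed under directed unions and graphs of groups.
Every $G\in\cH_0$ with $\lcm(G)<\infty$ satisfies the strong Atiyah conjecture.
\end{corollary}

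The class $\cH_0$ contains Higman's group, all groups acting properly on finite products of trees and preserving the factors, and $\SL_2(\Q)$; see Section~\ref{sec:examples}.
We know of no earlier proof of the conjecture for Higman's group or for the simple groups of Burger and Mozes.

\subsection{Rational operators}

Every $z\in L^0(G)$ has a \emph{relative inverse} $z^+$.
It is the unique element such that $zz^+z=z$, $z^+zz^+=z^+$, and both $zz^+$ and $z^+z$ are selfadjoint.

\begin{definition}\label{def:rational}
Let $\cR(G)$ be the smallest $*$-subalgebra of $L^0(G)$ that contains $\C G$ and is closed under relative inverses.
Its elements are called \emph{rational over $G$}.
We write $\cL_n(G)$ for the set of projections in $M_n(\cR(G))$.
\end{definition}

If $\Lambda(G)=\Z$, then $\cR(G)$ is a division ring and equals the division closure of $\C G$.
In this case the definition agrees with those of \cite{Lin00,Yin26}.
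Our second main result says that rationality does not depend on the ambient group.

\begin{theorem}\label{thm:descent}
Let $G\in\cH$ have a discrete rank group, and let $H\leq G$.
For $z\in L^0(H)$ the following are equivalent:
\begin{enumerate}
\item $z$ is rational over $G$.
\item $z$ is rational over $H$.
\end{enumerate}
\end{theorem}

The third main result describes kernels and rational operators over an amalgam.
Recall that the coproduct of two division rings over a common division subring is a free ideal ring.
Its universal field of fractions is called the \emph{field coproduct}; see \cite[Section~5.3]{Coh95}.

\begin{theorem}\label{thm:amalgam}
Let $G=A*_CB$, where $A,B\in\cH$ have discrete rank groups.
\begin{enumerate}
\item For $p_1\in\cL_n(A)$ and $p_2\in\cL_n(B)$,
\begin{equation}\label{eq:formula}
 \Tr(p_1\wedge p_2)=\max_{V\in\cL_n(C)}\bigl(\Tr(p_1\wedge V)+\Tr(p_2\wedge V)-\Tr V\bigr).
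\end{equation}
\item If $\Lambda(A)=\Lambda(B)=\Z$, then $\cR(G)$ is the field coproduct of $\cR(A)$ and $\cR(B)$ over $\cR(C)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:strategy}
The commutator on the Bass--Serre tree gives equation~\eqref{eq:formula} with the maximum taken over all projections $q\in M_n(L(C))$.
The difficulty is to replace $q$ by a rational projection.
We attach to $q$ a canonical filtration by projections that are rational over the larger group $A*_C(C\times\Z)$.
Being canonical, the filtration is fixed by the symmetries of the factor $\Z$, and so it lies in $M_n(L(C))$.
The criterion of Theorem~\ref{thm:descent} then makes it rational over $C$, and in particular the same for $A$ and for $B$.
Some member of the filtration does at least as well as $q$.
In turn, equation~\eqref{eq:formula} yields the criterion for the amalgam, so the two statements are proved together by induction.
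\end{remark}

\subsection{Organization}

Section~\ref{sec:preliminaries} contains the facts we need about rational operators, Sylvester rank functions and coproducts.
It also introduces Kronecker groups, the class on which the induction runs.
Section~\ref{sec:kernels} establishes equation~\eqref{eq:formula} for amalgams of Kronecker groups.
Section~\ref{sec:descent} shows that locally indicable groups are Kronecker groups and that the class is closed under finite extensions and amalgams.
The main theorems are deduced in Section~\ref{sec:graphs}.
Section~\ref{sec:examples} gives applications and shows that the discreteness hypothesis is needed.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Affiliated operators and rational projections}

A unital $*$-subalgebra of $L^0(G)$ is closed under relative inverses if and only if it is von Neumann regular, and its matrix algebras then have the same property; see \cite[Section~3]{Jai19}.
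Hence $\cL_n(G)$ contains the kernel projection of every matrix over $\cR(G)$ with $n$ columns, and it is closed under meets and joins.
We use the identity
\begin{equation}\label{eq:modular}
 \Tr(p\wedge q)+\Tr(p\vee q)=\Tr p+\Tr q
\end{equation}
for projections $p,q\in M_n(L(G))$.
For a matrix $T$ with $n$ columns we put $\nul T:=n-\rk T$.

\begin{lemma}\label{lem:cosets}
Let $H_1,H_2\leq G$ and $g_1,g_2\in G$.
If $z\ne0$ belongs to $L^0(H_1)g_1\cap L^0(H_2)g_2$, then there is $g\in H_1g_1\cap H_2g_2$ with $z\in L^0(H_1\cap H_2)g$.
\end{lemma}
\begin{proof}
The regular element $y:=(1+zz^*)^{-1/2}$ lies in $L(H_1)\cap L(H_2)=L(H_1\cap H_2)$.
The operator $yz$ is bounded and nonzero, and its Fourier coefficients are supported in $H_1g_1\cap H_2g_2$.
This set is therefore a coset $(H_1\cap H_2)g$, and $z=y^{-1}(yz)$ has the stated form.
\end{proof}

\begin{lemma}\label{lem:definable}
Let $H\leq G$ and $V\in\cL_n(H)$.
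There is a block matrix $K=(K_0\ \,K_1)$ over $\C H$, where $K_0$ has $n$ columns, with the following property.
If $T$ is a matrix over $L^0(G)$ with $n$ columns and kernel projection $p$, then
\begin{equation}\label{eq:definable}
 \Tr(p\wedge V)=\nul\begin{pmatrix}T&0\\K_0&K_1\end{pmatrix}-\nul K_1.
\end{equation}
In particular, $\Tr V=\nul K-\nul K_1\in\Lambda(H)$.
\end{lemma}
\begin{proof}
Call a subset of a power of $L^0(G)$ \emph{definable} if it has the form
\[
 \{x:K_0x+K_1y=0\text{ for some column }y\text{ over }L^0(G)\}
\]
with $K_0,K_1$ over $\C H$.
Definable sets are stable under finite intersections, products, permutations of coordinates and coordinate projections.
Let $\mathcal S$ be the set of $z\in L^0(H)$ such that left multiplication by $z$ and left multiplication by $z^*$ have definable graphs in $L^0(G)^2$.
Then $\mathcal S$ is a $*$-algebra containing $\C H$.
We have
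\[
 y=z^+x\quad\Longleftrightarrow\quad y\in z^*L^0(G)\ \text{ and }\ z^*zy=z^*x,
\]
and $(z^+)^*=(z^*)^+$.
So $\mathcal S$ is closed under relative inverses and contains $\cR(H)$.
It follows that $\{x:Vx=x\}$ is definable, say by $K$.
The map $(x,y)\mapsto x$ sends the kernel of the block matrix in \eqref{eq:definable} onto the range of $p\wedge V$, and its kernel is $\ker K_1$.
This gives \eqref{eq:definable}; the last assertion is the case $T=0$.
\end{proof}

If $\Lambda(G)$ is discrete, then $\Tr$ takes finitely many values on $\cL_n(G)$ by Lemma~\ref{lem:definable}.
The regular ring $\cR(G)$ is then semisimple Artinian, and it is a division ring when $\Lambda(G)=\Z$.

\subsection{Sylvester rank functions}

A \emph{Sylvester rank function} on a ring $R$ assigns a nonnegative real number $\rk'T$ to each matrix $T$ over $R$, in such a way that $\rk'0=0$, $\rk'1=1$, and
\[
 \rk'(ST)\leq\min(\rk'S,\rk'T),\qquad
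 \rk'\begin{pmatrix}S&*\\0&T\end{pmatrix}\geq
 \rk'\begin{pmatrix}S&0\\0&T\end{pmatrix}=\rk'S+\rk'T.
\]
The von Neumann rank is an example.
For an $r\times n$ matrix $T$, the number $n-\rk'T$ depends only on the left module $R^n/R^rT$.
In this way Sylvester rank functions correspond to the functions $\dim'$ on finitely presented modules that are additive on direct sums and satisfy $\dim'R=1$ and
\begin{equation}\label{eq:module-rank}
 \dim'M_3\leq\dim'M_2\leq\dim'M_1+\dim'M_3
\end{equation}
for all exact sequences $M_1\to M_2\to M_3\to0$; see \cite[Chapter~7]{Sch85}.

\begin{lemma}\label{lem:sylvester}
Let $T_1,T_2,K_0$ have the same number of columns, and let $K=(K_0\ \,K_1)$.
Every Sylvester rank function satisfies
\begin{equation}\label{eq:sylvester}
 \rk'\begin{pmatrix}T_1\\T_2\end{pmatrix}\leq
 \rk'\begin{pmatrix}T_1&0\\K_0&K_1\end{pmatrix}
 +\rk'\begin{pmatrix}T_2&0\\K_0&K_1\end{pmatrix}-\rk'K-\rk'K_1.
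\end{equation}
\end{lemma}
\begin{proof}
Put $S_i:=(T_i\ \,0)$.
One block column operation and one block row operation give
\[
 \rk'\begin{pmatrix}S_1\\K\end{pmatrix}+\rk'\begin{pmatrix}S_2\\K\end{pmatrix}
 =\rk'\begin{pmatrix}S_1&0\\K&0\\S_2&S_2\\0&K\end{pmatrix}
 \geq\rk'\begin{pmatrix}S_1\\S_2\\K\end{pmatrix}+\rk'K.
\]
The last block matrix is block triangular, with diagonal blocks $\binom{T_1}{T_2}$ and $K_1$.
\end{proof}

\subsection{Coproducts of semisimple rings}

Let $G=G_1*_{G_0}G_2$, where $\Lambda(G_1)$ and $\Lambda(G_2)$ are discrete.
Form the ring coproduct
\[
 R:=\cR(G_1)*_{\cR(G_0)}\cR(G_2).
\]
There are natural homomorphisms $\C G\to R\to L^0(G)$, and we pull $\rk$ back to $R$.
We need three published results.
\begin{enumerate}
\item[(a)] The ring $R$ is hereditary, and every projective $R$-module is a direct sum of modules induced from the two factors.
This is Bergman's theorem on coproducts of semisimple rings \cite[Corollaries~2.5 and~2.6]{Ber74}.
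\item[(b)] For every group $H$, the inclusion $\C H\to\cR(H)$ is an epimorphism of rings \cite[Proposition~6.1]{Jai19}.
Consequently $\C G\to R$ is an epimorphism.
\item[(c)] If $R'\to R$ is an epimorphism of rings, then two Sylvester rank functions on $R$ that agree on $R'$ are equal \cite[Theorem~8.1]{Li21}.
\end{enumerate}

For an idempotent matrix $e$ over $R$, put $\rho(R^ne):=\rk e$.
By (a), the additive function $\rho$ takes its values in a discrete group and is positive on nonzero finitely generated projective modules.
The \emph{inner rank} of an $r\times n$ matrix $T$ over $R$ is
\[
 \rk^\sharp T:=\min\{\rho(P):R^rT\subseteq P\subseteq R^n,\ P\text{ a finitely generated submodule}\}.
\]
The first assertion below is due to Schofield \cite[Chapter~1]{Sch85}; we recall the argument.

\begin{lemma}\label{lem:inner}
The inner rank is a Sylvester rank function on $R$ with the following properties.
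\begin{enumerate}
\item We have $\rk^\sharp\geq\rk$, with equality for matrices over $\cR(G_1)$ and for matrices over $\cR(G_2)$.
\item If $\rk^\sharp=\rk$ on $\C G$, then $\rk^\sharp=\rk$ on $R$, and $R\to L^0(G)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $R$ is hereditary, finitely generated submodules of finitely presented modules are finitely presented.
The Euler characteristic $\chi(R^n/P):=n-\rho(P)$ is well defined and additive on short exact sequences of such modules.
Let $\dim^\sharp M$ be the maximum of $\chi(Q)$ over the finitely presented quotients $Q$ of $M$.
Then $\dim^\sharp(R^n/R^rT)=n-\rk^\sharp T$ and $\dim^\sharp R=1$.

Consider an exact sequence $M_1\to M_2\to M_3\to0$ and a finitely presented quotient $Q$ of $M_2$.
If $Q_1\subseteq Q$ is the image of $M_1$, then $Q/Q_1$ is a quotient of $M_3$ and $\chi(Q)=\chi(Q_1)+\chi(Q/Q_1)$.
This proves the second inequality in \eqref{eq:module-rank}, and the first is clear.
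It also gives subadditivity on direct sums, while superadditivity is clear.

(1) If $R^rT\subseteq P$, then $T$ factors through $P$, so $\rk T\leq\rho(P)$.
If $T$ is a matrix over one of the semisimple factors, then $P:=R^rT$ is a direct summand of $R^n$ with $\rho(P)=\rk T$.

(2) The equality on $R$ follows from (b) and (c).
A nonzero element of $R$ has positive inner rank, so its image in $L^0(G)$ is nonzero.
\end{proof}

\subsection{Free extensions and Kronecker groups}

For a $G$-set $X$, let $F(X)$ be the free group on $X$, with the induced action of $G$.
We call $F(X)\rtimes G$ a \emph{free extension} of $G$.
For $H\leq G$ we have
\begin{equation}\label{eq:free-extension}
 F(G/H)\rtimes G=G*_H(H\times\langle t\rangle),
\end{equation}
where $t$ is the generator of infinite order indexed by the coset $H$.
An \emph{iterated free extension} $\widetilde G$ is obtained from $G$ by finitely many such steps, possibly none.
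It comes with a surjection $\widetilde G\to G$.

\begin{definition}\label{def:kronecker}
A group $G$ has the \emph{descent property} if
\[
 \cR(G)\cap L^0(H)=\cR(H)\qquad\text{for every }H\leq G.
\]
It is a \emph{Kronecker group} if every iterated free extension of $G$ has a discrete rank group and the descent property.
\end{definition}

\begin{lemma}\label{lem:elementary}
Let $H\leq G$.
The preimage of $H$ in an iterated free extension of $G$ is an iterated free extension of $H$.
Subgroups and free extensions of Kronecker groups are Kronecker groups.
\end{lemma}
\begin{proof}
The first assertion follows by restricting the actions, and the assertion on free extensions holds by definition.
For an $H$-set $X$, the group $F(X)\rtimes H$ embeds in $F(G\times_HX)\rtimes G$.
By induction, every iterated free extension of $H$ embeds in one of $G$.
Discreteness of the rank group and the descent property both pass to subgroups.
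\end{proof}

\section{Kernels over amalgams}\label{sec:kernels}

The aim of this section is equation~\eqref{eq:formula} for Kronecker groups.

\subsection{The commutator on the tree}

The first step holds for all groups.
It uses the operator of Julg and Valette \cite{JV84}, which underlies \cite{Con94,Lin93} and plays the role of the liberation dual systems of \cite{Yin26}.
Belinschi, Bercovici and Liu \cite{BBL19} obtained closely related identities for atoms of operator-valued free convolutions by subordination.
For scalar amalgamation, see also \cite{SS15,ACSY24}.

\begin{proposition}\label{prop:analytic}
Let $G=A*_CB$, and let $p_1\in M_n(L(A))$ and $p_2\in M_n(L(B))$ be projections.
For a projection $q\in M_n(L(C))$ put
\[
 f(q):=\Tr(p_1\wedge q)+\Tr(p_2\wedge q)-\Tr q.
\]
Then $\Tr(p_1\wedge p_2)=\max_qf(q)$.
\end{proposition}
\begin{proof}
By \eqref{eq:modular}, every $q$ satisfies
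\begin{equation}\label{eq:defect}
 f(q)=\Tr(p_1\wedge p_2\wedge q)-\Tr p',\qquad p':=q-(p_1\wedge q)\vee(p_2\wedge q).
\end{equation}
Hence $f(q)\leq\Tr p$, where $p:=p_1\wedge p_2$.

Let $E:M_n(L(G))\to M_n(L(C))$ be the trace-preserving conditional expectation, and take for $q$ the support of $E(p)$.
Then $p\leq q$, so it suffices to show that $p'=0$.

Let $Y\subseteq G$ consist of $C$ together with the elements whose reduced expression ends with a letter in $A\setminus C$.
The set $Y$ is invariant under left multiplication by $A$, and $Y\setminus C$ is invariant under left multiplication by $B$.
Let $P_1,P_2,e$ be the projections of $\ell^2(G)^n$ onto $\ell^2(Y)^n$, $\ell^2(Y\setminus C)^n$, $\ell^2(C)^n$, respectively.
Then $P_i$ commutes with $p_i\wedge q$.
Since $p\leq p_i\wedge q$ and $p'(p_i\wedge q)=0$, we have
\[
 p'P_ip=p'(p_i\wedge q)P_ip=0\qquad(i=1,2).
\]
Subtracting gives $p'ep=0$.
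The identity $exe=E(x)e$ now yields $E(p')E(p)e=ep'epe=0$, and hence $E(p')q=0$.
As $p'\leq q$, this means that $E(p')=0$.
Therefore $p'=0$.
\end{proof}

\subsection{Rational filtrations of a projection}

The next lemma constructs a filtration of Harder--Narasimhan type \cite{HN75}.
As in that theory, uniqueness will be used to descend the filtration to a smaller ring.

\begin{lemma}\label{lem:filtration}
Let $\Lambda(G)$ be discrete, and let $q\in M_n(L(G))$ be any projection.
For all but finitely many $s\in(0,1)$, the function
\[
 h_s(V):=\Tr(q\wedge V)-s\Tr V
\]
has a unique maximizer $V_s$ on $\cL_n(G)$.
The map $s\mapsto V_s$ is a step function, and
\begin{equation}\label{eq:domination}
 \Tr q=\int_0^1\Tr V_s\,ds,\qquad
 \Tr(q\wedge W)\leq\int_0^1\Tr(W\wedge V_s)\,ds\quad\text{for }W\in\cL_n(G).
\end{equation}
\end{lemma}
\begin{proof}
Equation~\eqref{eq:modular} and the inequality $(q\wedge V)\vee(q\wedge V')\leq q\wedge(V\vee V')$ give
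\begin{equation}\label{eq:supermodular}
 h_s(V\wedge V')+h_s(V\vee V')\geq h_s(V)+h_s(V').
\end{equation}
Fix $W\in\cL_n(G)$, and let $g_W(s)$ be the supremum of $h_s(V)$ over $V\in\cL_n(G)$ with $V\leq W$.
Such $V$ have finitely many possible traces $k$.
If $a_k$ is the supremum of $\Tr(q\wedge V)$ over those of trace $k$, then
\[
 g_W(s)=\max_k(a_k-sk).
\]
For all but finitely many $s$, a single value $k$ attains this maximum.
Fix such an $s$, and choose $\gamma>0$ so that $h_s(V)>g_W(s)-2\gamma$ forces $\Tr V=k$ for $V\leq W$.

Suppose that $V,V'\leq W$ satisfy $h_s(V),h_s(V')>g_W(s)-\gamma$.
By \eqref{eq:supermodular}, $h_s(V\wedge V')>g_W(s)-2\gamma$.
So $V$, $V'$ and $V\wedge V'$ have the same trace, and $V=V'$.
The supremum is therefore attained at a unique projection $V_{W,s}$.
This projection is constant on each interval on which $k$ is constant, and $g_W'(s)=-\Tr V_{W,s}$.
Since $g_W(0)=\Tr(q\wedge W)$ and $g_W(1)=0$, we obtain
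\begin{equation}\label{eq:integral}
 \Tr(q\wedge W)=\int_0^1\Tr V_{W,s}\,ds.
\end{equation}
The case $W=1$ defines $V_s$ and gives the first formula in \eqref{eq:domination}.

For general $W$, inequality~\eqref{eq:supermodular} and the maximality of $V_s$ give $h_s(V_{W,s}\wedge V_s)\geq h_s(V_{W,s})$.
By uniqueness, $V_{W,s}\leq W\wedge V_s$.
The second formula now follows from \eqref{eq:integral}.
\end{proof}

\begin{proposition}\label{prop:filtration-descent}
Let $A$ be a Kronecker group, let $C\leq A$, and let $q\in M_n(L(C))$ be a projection.
Let $(V_s)$ be the filtration of $q$ in $\cL_n(C)$ given by Lemma~\ref{lem:filtration}.
Then
\[
 \Tr(q\wedge W)\leq\int_0^1\Tr(W\wedge V_s)\,ds\qquad\text{for every }W\in\cL_n(A).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:free-extension}, the group $\widehat A:=A*_C(C\times\langle t\rangle)$ is a free extension of $A$.
It has a discrete rank group and the descent property.
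Let $(\widehat V_s)$ be the filtration of $q$ in $\cL_n(\widehat A)$.
It suffices to show that $\widehat V_s\in\cL_n(C)$.
Indeed, $\widehat V_s$ then maximizes $h_s$ on $\cL_n(C)$, so that $\widehat V_s=V_s$ for all but finitely many $s$, and \eqref{eq:domination} applies to $\widehat A$.

Consider the following trace-preserving automorphisms of $L(\widehat A)$: conjugation by $t$, and, for $|\lambda|=1$, the automorphism that fixes $A$ and sends $t$ to $\lambda t$.
They preserve $\C\widehat A$, and hence $\cL_n(\widehat A)$.
They also fix $q$.
By uniqueness, they fix $\widehat V_s$.

Let $g$ be in the Fourier support of an entry of $\widehat V_s$.
The Fourier coefficients are square summable and invariant under conjugation by $t$, so $g$ commutes with $t^k$ for some $k\ne0$.
The element $t^k$ fixes exactly one vertex of the Bass--Serre tree of $\widehat A$, and therefore $g\in C\times\langle t\rangle$.
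Invariance under the second family of automorphisms gives $g\in C$.
Thus the entries of $\widehat V_s$ lie in $\cR(\widehat A)\cap L^0(C)=\cR(C)$.
\end{proof}

\subsection{The rank formula}

\begin{proposition}\label{prop:formula}
Let $G=A*_CB$, where $A$ and $B$ are Kronecker groups.
\begin{enumerate}
\item Equation~\eqref{eq:formula} holds for all $p_1\in\cL_n(A)$ and $p_2\in\cL_n(B)$.
\item We have $\Lambda(G)=\Lambda(A)+\Lambda(B)$.
\item If a Sylvester rank function $\rk'$ on $\C G$ agrees with $\rk$ on $\C A$ and on $\C B$, then $\rk'\leq\rk$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Proposition~\ref{prop:analytic}, there is a projection $q\in M_n(L(C))$ with $f(q)=\Tr(p_1\wedge p_2)$.
Let $(V_s)$ be its filtration in $\cL_n(C)$.
Apply Proposition~\ref{prop:filtration-descent} to $A$ with $W=p_1$ and to $B$ with $W=p_2$.
Together with the first formula in \eqref{eq:domination}, this gives
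\[
 f(q)\leq\int_0^1f(V_s)\,ds.
\]
Since $q$ maximizes $f$, we have $f(V_s)=f(q)$ for some $s$.

(2) Every finitely presented $\C G$-module has a presentation matrix of the form
\begin{equation}\label{eq:linearization}
 T=\begin{pmatrix}T_1\\T_2\end{pmatrix},\qquad T_1\text{ over }\C A,\quad T_2\text{ over }\C B.
\end{equation}
To see this, start from any finite presentation, and write each group element in the relations as a word $g_1\cdots g_l$ in $A\cup B$.
If this word multiplies a generator $x$, add generators $x_1,\ldots,x_l$ with the relations $x_l=g_lx$ and $x_j=g_jx_{j+1}$ for $j<l$.
The original relations then have scalar coefficients.

Nullities depend only on the presented module, so we may restrict attention to matrices \eqref{eq:linearization}.
If $p_i$ is the kernel projection of $T_i$, then $\nul T=\Tr(p_1\wedge p_2)$.
By (1), this equals $f(V)$ for some $V\in\cL_n(C)$.
We have $p_1\wedge V\in\cL_n(A)$ and $p_2\wedge V\in\cL_n(B)$, so $f(V)\in\Lambda(A)+\Lambda(B)$ by Lemma~\ref{lem:definable}.
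The reverse inclusion is clear.

(3) It is again enough to treat the matrices \eqref{eq:linearization}.
Choose $V$ as in (2), and choose $K$ over $\C C$ for $V$ as in Lemma~\ref{lem:definable}.
By \eqref{eq:definable}, the identity $\nul T=f(V)$ reads
\[
 \rk T=\rk\begin{pmatrix}T_1&0\\K_0&K_1\end{pmatrix}
 +\rk\begin{pmatrix}T_2&0\\K_0&K_1\end{pmatrix}-\rk K-\rk K_1.
\]
Each matrix on the right is a matrix over $\C A$ or over $\C B$, so we may replace $\rk$ by $\rk'$ there.
Lemma~\ref{lem:sylvester} then gives $\rk'T\leq\rk T$.
\end{proof}

\section{Descent of rationality}\label{sec:descent}

We now produce Kronecker groups.

\subsection{Locally indicable groups}

Throughout this subsection, $G$ is locally indicable.
Jaikin-Zapirain and L\'opez-\'Alvarez \cite[Theorem~1.1]{JL20} proved that $\Lambda(G)=\Z$.
Thus $\cR(S)$ is a division ring for every $S\leq G$, and it is generated as a division ring by $\C S$.

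Let $\phi:S\to\Z$ be a surjection with kernel $N$, and let $\phi(s)=1$.
The subspaces $\cR(N)s^k$ are independent, since they lie in distinct eigenspaces of the automorphisms $g\mapsto\lambda^{\phi(g)}g$, $|\lambda|=1$.
Their sum is a skew Laurent polynomial ring, which is an Ore domain with field of fractions $\cR(S)$.
Hence, for a central indeterminate $x$, the assignment $g\mapsto gx^{\phi(g)}$ extends uniquely to an embedding of $\C$-algebras
\[
 \epsilon:\cR(S)\longrightarrow\cR(S)((x)),\qquad
 \epsilon(z)=\sum_{k\geq k_0}z_kx^k,\qquad z_k\in\cR(N)s^k.
\]
We call the $z_k$ the \emph{Laurent coefficients} of $z$.

The following induction principle goes back to Hughes \cite{Hug70}; see also \cite{DHS04,JL20}.
We include a proof of the form that we use.

\begin{lemma}\label{lem:complexity}
There is an ordinal-valued function $c$ on $\cR(G)$, invariant under right multiplication by $G$, with the following property.
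If $z$ is not a scalar multiple of a group element, then there are $g\in G$, a subgroup $S\leq G$ and a surjection $\phi:S\to\Z$ such that $zg\in\cR(S)$ and every nonzero Laurent coefficient $w$ of $zg$ satisfies $c(w)<c(z)$.
\end{lemma}
\begin{proof}
Consider formal terms built from \emph{leaves} $\lambda g$, with $\lambda\in\C$ and $g\in G$, by sums, products, and inverses of terms with nonzero value.
Every element of $\cR(G)$ is the value of a term.
Let $\oplus$ be the natural sum of ordinals, which is strictly increasing in each argument.
Let $\varepsilon_\alpha\geq\alpha$ be the $\alpha$th solution of $\omega^\beta=\beta$.
Assign to each term an ordinal $c$ and a group element $\mathrm g$ as follows:
\[
\begin{array}{c|cccc}
 &\lambda g&\theta_1+\theta_2&\theta_1\theta_2&\theta^{-1}\\ \hline
 c&1&c(\theta_1)\oplus c(\theta_2)&\omega^{c(\theta_1)\oplus c(\theta_2)}&\varepsilon_{c(\theta)}\\
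 \mathrm g&g&\mathrm g(\theta_1)&\mathrm g(\theta_1)\mathrm g(\theta_2)&\mathrm g(\theta)^{-1}
\end{array}
\]
Let $c(z)$ be the least value of $c(\theta)$ over the terms $\theta$ with value $z$.

Multiplication by $a,b\in G$ can be absorbed into the leaves by the rules
\[
 a(\theta_1+\theta_2)b=a\theta_1b+a\theta_2b,\qquad
 a(\theta_1\theta_2)b=(a\theta_1)(\theta_2b),\qquad
 a\theta^{-1}b=(b^{-1}\theta a^{-1})^{-1}.
\]
This preserves $c(\theta)$ and replaces $\mathrm g(\theta)$ by $a\,\mathrm g(\theta)b$.
In particular, $c(zg)=c(z)$.

Take a term $\theta$ for $z$ with $c(\theta)=c(z)$.
After multiplying $z$ on the right by a group element, we may assume that $\mathrm g(\theta)=1$.
Working from the outside inwards, replace each product $\theta_1\theta_2$ by $(\theta_1g_1^{-1})(g_1\theta_2)$, where $g_1=\mathrm g(\theta_1)$.
We may thus assume that $\mathrm g(\theta_1)=1$ in every product occurring in $\theta$.
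Let $S$ be generated by the group elements in the leaves.
Then $z\in\cR(S)$ and $S\ne1$, so there is a surjection $\phi:S\to\Z$.

Define the degree of a subterm $\eta$ as $\phi(\mathrm g(\eta))$.
Call $\eta$ \emph{homogeneous} if, in each sum occurring in it, the two summands have equal degrees.
The value of a homogeneous term has at most one nonzero Laurent coefficient, namely itself, and this coefficient sits in the degree of the term.
If $\theta$ were homogeneous, our normalization would force every subterm to have degree zero, and $\phi$ would vanish.
So $\theta$ is not homogeneous.

It remains to prove the following claim by induction on $\eta$: if $\eta$ is not homogeneous, then every nonzero Laurent coefficient of its value has a term $\eta'$ with $c(\eta')<c(\eta)$.
For homogeneous $\eta$ the same holds with a weak inequality.

Let $\eta=\eta_1+\eta_2$.
If both summands are homogeneous, then their degrees differ, and each nonzero coefficient is the value of $\eta_1$ or of $\eta_2$.
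Otherwise the claim follows from the strict monotonicity of $\oplus$.

Let $\eta=\eta_1\eta_2$.
One factor is not homogeneous.
Each coefficient is a finite sum of products of coefficients of the two factors, and each such product has a term of complexity less than $\omega^{c(\eta_1)\oplus c(\eta_2)}$.
The ordinals below a power of $\omega$ are closed under $\oplus$, which proves the claim.

Let $\eta=\eta_1^{-1}$.
Each coefficient is a finite sum of products whose factors are $-1$, coefficients of $\eta_1$, and the inverse of the lowest coefficient of $\eta_1$.
All these factors have terms of complexity less than $\varepsilon_{c(\eta_1)}$.
The ordinals below $\varepsilon_{c(\eta_1)}$ are closed under $\oplus$ and under $\beta\mapsto\omega^\beta$, which proves the claim.
\end{proof}

The inductive step in the next proof is Kronecker's argument.
Rationality is a linear dependence among the rows of a Hankel matrix, and such a dependence descends to any division ring containing the entries.

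\begin{proposition}\label{prop:indicable}
Locally indicable groups are Kronecker groups.
\end{proposition}
\begin{proof}
Free extensions of locally indicable groups are locally indicable.
It therefore suffices to prove the descent property for $G$.
We show by induction on $c(z)$ that every $z\in\cR(G)$ satisfies
\begin{equation}\label{eq:coset-descent}
 z\in L^0(H)g\quad\Longrightarrow\quad z\in\cR(H)g\qquad(H\leq G,\ g\in G).
\end{equation}
This is clear for scalar multiples of group elements, and it is unaffected by multiplying $z$ on the right by a group element.
By Lemma~\ref{lem:complexity}, we may assume that $z\in\cR(S)$ and that \eqref{eq:coset-descent} holds for the Laurent coefficients of $z$ with respect to $\phi:S\to\Z$.
By Lemma~\ref{lem:cosets} and a further translation by an element of $S$, we may also assume that $H\leq S$ and $z\in L^0(H)$.

Extend $\phi$ to the locally indicable group $S*_H(H\times\langle t\rangle)$ by $\phi(t)=0$.
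By uniqueness, the embedding $\epsilon$ of this group extends that of $S$, and $\epsilon(t)=t$.
Since $z$ commutes with $t$, so does each $z_k$.
As $S\cap tSt^{-1}=H$, Lemma~\ref{lem:cosets} gives $z_k\in L^0(H)$.
We also have $z_k\in L^0(N)s^k$.
Hence $z_k=0$ unless $k\in\phi(H)$.
If $h\in H$ and $\phi(h)=k$, then Lemma~\ref{lem:cosets} and the induction hypothesis give
\begin{equation}\label{eq:coefficients}
 z_k\in\cR(H\cap N)h.
\end{equation}
If $\phi(H)=0$, then $\epsilon(z)=z_0=\epsilon(z_0)$, so $z=z_0\in\cR(H)$.

Otherwise, let $\phi(H)=l\Z$ with $l\geq1$, and choose $h\in H$ with $\phi(h)=l$.
By the Ore property, there is a nonzero skew Laurent polynomial $b$ such that $\epsilon(b)\epsilon(z)$ has finitely many nonzero coefficients.
Only powers of $x^l$ occur in $\epsilon(z)$.
We may therefore keep the part of $b$ in a single residue class of degrees modulo $l$, and multiply it on the left by a power of $s$.
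In this way we arrange that $b=\sum_{j=0}^rb_jh^j\ne0$ with $b_j\in\cR(N)$.
For all sufficiently large $k$,
\begin{equation}\label{eq:hankel}
 \sum_{j=0}^rb_jw_{jk}=0,\qquad w_{jk}:=h^jz_{l(k-j)}h^{-k}.
\end{equation}
By \eqref{eq:coefficients}, all $w_{jk}$ lie in the division ring $\cR(H\cap N)$.
Choose a right $\cR(H\cap N)$-linear map $\cR(N)\to\cR(H\cap N)$ that does not annihilate all $b_j$, and apply it to \eqref{eq:hankel}.
We may thus assume that $b_j\in\cR(H\cap N)$ for every $j$.
Then $\epsilon(bz)$ has finitely many nonzero coefficients, all in $\cR(H)$.
Since $\epsilon$ is injective, $bz$ is their sum.
Hence $z=b^{-1}(bz)\in\cR(H)$.
\end{proof}

\subsection{Finite extensions}

\begin{proposition}\label{prop:finite}
A group with a Kronecker subgroup of finite index is a Kronecker group.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:elementary}, the hypothesis passes to iterated free extensions.
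So let $G$ have a normal Kronecker subgroup $G_0$ of finite index $k$; we show that $G$ has a discrete rank group and the descent property.
Restricting matrices to $G_0$ gives $\Lambda(G)\subseteq\frac1k\Lambda(G_0)$.

Let $\Sigma$ be a transversal for $G_0$ in $G$.
The sum $\sum_{g\in\Sigma}L^0(G_0)g$ is direct, as one sees by clearing denominators and comparing Fourier supports.
By Maschke's argument, a crossed product of a regular $\C$-algebra by a finite group is regular.
Thus the $*$-algebras $\bigoplus_g\cR(G_0)g$ and $\bigoplus_gL^0(G_0)g$ are closed under relative inverses.
The first contains $\C G$, and the second contains $L(G)$.
Since every affiliated operator is a fraction of bounded operators,
\begin{equation}\label{eq:crossed}
 \cR(G)=\bigoplus_{g\in\Sigma}\cR(G_0)g,\qquad L^0(G)=\bigoplus_{g\in\Sigma}L^0(G_0)g.
\end{equation}
Given $H\leq G$, put $H_0:=H\cap G_0$, and choose $\Sigma$ to contain a transversal for $H_0$ in $H$.
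Let $z\in\cR(G)\cap L^0(H)$.
Comparing \eqref{eq:crossed} for $G$ and for $H$, we find that $z=\sum_{h\in\Sigma\cap H}z_hh$ with $z_h\in\cR(G_0)\cap L^0(H_0)=\cR(H_0)$.
So $z\in\cR(H)$.
\end{proof}

\subsection{Amalgams}

To prove the descent property of an amalgam, we compare two splittings of its free extension.
The last step of the proof is a version, over a semisimple ring, of the tensor criterion of Yin \cite[Lemma~2.5]{Yin26}.

\begin{proposition}\label{prop:amalgam}
If $A$ and $B$ are Kronecker groups, then so is $G=A*_CB$.
\end{proposition}
\begin{proof}
An iterated free extension of $G$ is the amalgam of the preimages of $A$ and $B$ over the preimage of $C$.
These preimages are Kronecker groups by Lemma~\ref{lem:elementary}.
By Proposition~\ref{prop:formula}(2), every iterated free extension of $G$ has a discrete rank group.
It remains to show that an amalgam $G$ of Kronecker groups has the descent property.

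Fix $H\leq G$, and consider the two splittings
\begin{equation}\label{eq:two-splittings}
 \widetilde G:=F(G/H)\rtimes G=G*_H(H\times\langle t\rangle)=\widetilde A*_{\widetilde C}\widetilde B,
\end{equation}
where $\widetilde A=F(G/H)\rtimes A$, and similarly for $B$ and $C$.
All subgroups of $\widetilde G$ have discrete rank groups.
Put
\[
 R_0:=\cR(H),\qquad R_1:=\cR(G),\qquad R_2:=\cR(H\times\langle t\rangle),\qquad R:=R_1*_{R_0}R_2.
\]
Let $\rk^\sharp$ be the inner rank of $R$, pulled back to $\C\widetilde G$.
Call a subgroup of $\widetilde G$ \emph{good} if $\rk^\sharp=\rk$ on its group algebra.
Subgroups and conjugates of good subgroups are good, and so are directed unions.
By Lemma~\ref{lem:inner}(1), we have $\rk^\sharp\geq\rk$, and the groups $G$ and $H\times\langle t\rangle$ are good.
Proposition~\ref{prop:formula}(3) supplies the opposite inequality in the following situation:
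\begin{equation}\label{eq:good}
 \text{a subgroup of $\widetilde G$ that is an amalgam of two good Kronecker groups is good.}
\end{equation}

We claim that $\widetilde A$ is good.
Let $g_1H,\ldots,g_kH$ lie in distinct $A$-orbits of $G/H$.
Put $t_j:=g_jtg_j^{-1}$ and $H_j:=A\cap g_jHg_j^{-1}$.
The groups $A_j:=\langle A,t_1,\ldots,t_j\rangle$ satisfy
\[
 A_0=A,\qquad A_j=A_{j-1}*_{H_j}(H_j\times\langle t_j\rangle).
\]
Both factors are subgroups of $\widetilde A$, and hence Kronecker groups.
The second factor is good, since it is conjugate into $H\times\langle t\rangle$.
By \eqref{eq:good} and induction, $A_k$ is good.
The group $\widetilde A$ is the directed union of such subgroups, which proves the claim.
In the same way $\widetilde B$ is good.
Applying \eqref{eq:good} to the second splitting in \eqref{eq:two-splittings}, we see that $\widetilde G$ is good.
By Lemma~\ref{lem:inner}(2), the map from $R$ to $U:=L^0(\widetilde G)$ is injective.

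Now let $z\in R_1\cap L^0(H)$.
Then $z$ commutes with $t$ in $U$, and therefore in $R$.
The element $1\otimes1$ of the bimodule $U\otimes_{R_0}U$ commutes with $R_0$.
By the universal property of the coproduct, there is a derivation $\partial:R\to U\otimes_{R_0}U$ with
\[
 \partial a=0\quad(a\in R_1),\qquad \partial b=b\otimes1-1\otimes b\quad(b\in R_2).
\]
Applying $\partial$ to $zt=tz$ gives
\begin{equation}\label{eq:tensor}
 zt\otimes1-z\otimes t=t\otimes z-1\otimes tz.
\end{equation}
Since $R_0$ is semisimple, there is a right $R_0$-linear retraction $\varphi:R_1\to R_0$.
We have $R_1\cap R_1t=0$ by Lemma~\ref{lem:cosets}, and $t$ commutes with $R_0$.
So $a+a't\mapsto\varphi(a')$ is a right $R_0$-linear map on $R_1\oplus R_1t$, and it extends to a right $R_0$-linear map $\psi:U\to R_0$.
The map $u\otimes v\mapsto\psi(u)v$ turns \eqref{eq:tensor} into $\varphi(z)=z$.
Hence $z\in R_0=\cR(H)$.
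\end{proof}

\section{Graphs of groups}\label{sec:graphs}

This section completes the proofs of the results stated in the introduction.
We refer to \cite{Ser80} for graphs of groups.

\begin{proposition}\label{prop:graph}
Let $G$ be the fundamental group of a graph of Kronecker groups $G_v$.
Then $\Lambda(G)=\sum_v\Lambda(G_v)$.
If the graph is finite, then $G$ is a Kronecker group.
\end{proposition}
\begin{proof}
The group $G$ is the directed union of the fundamental groups of finite connected subgraphs.
The rank group of a directed union is the union of the rank groups, so we may assume that the graph is finite.
Then $G$ is obtained from the vertex groups by finitely many amalgams and HNN extensions.
Amalgams are covered by Propositions~\ref{prop:formula}(2) and~\ref{prop:amalgam}.

Let $G$ be the HNN extension of a Kronecker group $A$ along an injection $\alpha:C\to A$, where $C\leq A$.
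We use the construction of Higman, Neumann and Neumann \cite{HNN49}.
By Proposition~\ref{prop:indicable}, the group $\Z$ is a Kronecker group with $\Lambda(\Z)=\Z$.
So $A*\Z$ is a Kronecker group with rank group $\Lambda(A)$.
We have
\[
 G*\Z\cong\langle A,u,v\mid ucu^{-1}=v\alpha(c)v^{-1}\ (c\in C)\rangle
 =(A*\langle u\rangle)*_{A*C}(A*\langle v\rangle),
\]
where $A*C$ is embedded as $\langle A,uCu^{-1}\rangle$ and as $\langle A,v\alpha(C)v^{-1}\rangle$.
Hence $G*\Z$ is a Kronecker group with rank group $\Lambda(A)$.
The same follows for its subgroup $G$, which contains $A$.
\end{proof}

\begin{lemma}\label{lem:union}
If $G$ is a directed union of Kronecker groups $G_i$ and $\Lambda(G)$ is discrete, then $G$ is a Kronecker group.
\end{lemma}
\begin{proof}
An iterated free extension $\widetilde G$ is the directed union of the preimages $\widetilde G_i$.
A free extension of a group is the fundamental group of a graph of groups with that group as its only vertex group, and with one loop for each orbit.
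Repeated use of Proposition~\ref{prop:graph} therefore gives $\Lambda(\widetilde G_i)=\Lambda(G_i)$.
So $\Lambda(\widetilde G)=\Lambda(G)$ is discrete.

Let $H\leq\widetilde G$ and $z\in\cR(\widetilde G)\cap L^0(H)$.
Then $z\in\cR(\widetilde G_i)$ for some $i$.
Lemma~\ref{lem:cosets} gives $z\in L^0(H\cap\widetilde G_i)$, and the descent property of $\widetilde G_i$ gives $z\in\cR(H)$.
\end{proof}

\begin{proposition}\label{prop:class}
Every $G\in\cH$ with a discrete rank group is a Kronecker group.
\end{proposition}
\begin{proof}
Consider the class of groups that either are Kronecker groups or have a nondiscrete rank group.
It contains the locally indicable groups by Proposition~\ref{prop:indicable}.
In each operation of Definition~\ref{def:class}, the given groups are subgroups of $G$, so their rank groups are discrete whenever $\Lambda(G)$ is.
The class is therefore closed under the first operation by Proposition~\ref{prop:finite}, and under the second by Lemma~\ref{lem:union}.
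It is closed under the third by Proposition~\ref{prop:graph} and Lemma~\ref{lem:union}.
Hence it contains $\cH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The vertex groups are Kronecker groups by Proposition~\ref{prop:class}, so Proposition~\ref{prop:graph} gives the formula.
The second assertion follows because $\lcm(G_v)$ divides $\lcm(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hierarchy}]
Consider the groups $G\in\cH$ that satisfy the strong Atiyah conjecture or have $\lcm(G)=\infty$.
This class contains the locally indicable groups by \cite[Theorem~1.1]{JL20} and the elementary amenable groups by \cite[Theorem~1.5]{Lin93}.
It is closed under directed unions, and it is closed under graphs of groups by Theorem~\ref{thm:main}.
So it contains $\cH_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
The implication $(2)\implies(1)$ is clear.
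The converse is the descent property, which holds by Proposition~\ref{prop:class}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amalgam}]
By Proposition~\ref{prop:class}, $A$ and $B$ are Kronecker groups.
Assertion (1) is Proposition~\ref{prop:formula}(1).

For (2), note that $\Lambda(G)=\Z$ by Proposition~\ref{prop:formula}(2).
So $\cR(G)$ is a division ring, generated by the image of $R:=\cR(A)*_{\cR(C)}\cR(B)$.
Lemma~\ref{lem:inner} and Proposition~\ref{prop:formula}(3) give $\rk^\sharp=\rk$ on $R$.
Finitely generated projective $R$-modules are free, so a full $n\times n$ matrix over $R$ has inner rank $n$.
Every full matrix therefore becomes invertible over $\cR(G)$.
This property characterizes the universal field of fractions of a free ideal ring \cite[Section~4.5]{Coh95}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Groups satisfying the conjecture}

\begin{example}\label{ex:higman}
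Higman's group \cite{Hig51} is
\[
 G:=\langle a_i\ (i\in\Z/4\Z)\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\rangle.
\]
The subgroups $B_i:=\langle a_i,a_{i+1}\rangle$ are solvable Baumslag--Solitar groups, and
\[
 G=\bigl(B_1*_{\langle a_2\rangle}B_2\bigr)*_{\langle a_1,a_3\rangle}\bigl(B_3*_{\langle a_4\rangle}B_4\bigr).
\]
Thus $G$ is a torsion-free group in $\cH_0$, and $\Lambda(G)=\Z$.
In particular, every nonzero element of $\C G$ is injective on $\ell^2(G)$.
The group $G$ is perfect and has no nontrivial finite quotient, so it is neither locally indicable nor residually finite.
\end{example}

\begin{example}\label{ex:trees}
Let $G$ act without inversions on trees $T_1,\ldots,T_k$, and suppose that the stabilizer of every $k$-tuple of vertices belongs to $\cH_0$.
A vertex stabilizer in $T_k$ satisfies the same hypothesis for $T_1,\ldots,T_{k-1}$.
By induction, $G\in\cH_0$.

After subdividing edges, this applies to every group that acts on each of the trees and acts properly on their product.
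Such a group satisfies the strong Atiyah conjecture whenever $\lcm(G)<\infty$, as is the case for cocompact actions.
In particular, the finitely presented torsion-free simple groups of Burger and Mozes \cite{BM00} have rank group $\Z$.
Each of them is an amalgam of two free groups of finite rank.
By Theorem~\ref{thm:amalgam}, its rational operators form the field coproduct of two free fields over a third.
\end{example}

\begin{example}\label{ex:sl2}
The group $\SL_2(\Z[1/N])$ acts without inversions on the Bruhat--Tits trees of the primes dividing $N$.
The stabilizer of a tuple of vertices is commensurable with $\SL_2(\Z)$.
It is finitely generated and virtually free, and hence the fundamental group of a graph of finite groups.
By Example~\ref{ex:trees}, the groups $\SL_2(\Z[1/N])$ belong to $\cH_0$, and so does their directed union $\SL_2(\Q)$.
The finite subgroups of $\SL_2(\Q)$ have orders $1,2,3,4,6$.
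Therefore
\[
 \Lambda(\SL_2(\Q))=\tfrac1{12}\Z.
\]
\end{example}

\subsection{The hypotheses}

The formula of Theorem~\ref{thm:main} fails without discreteness, even for elementary amenable groups.

\begin{example}\label{ex:lamplighter}
The lamplighter group $G=\Z/2\Z\wr\Z$ is an HNN extension of the locally finite group $A=\bigoplus_\Z\Z/2\Z$.
We have $\Lambda(A)=\Z[1/2]$, whereas $1/3\in\Lambda(G)$ by Grigorchuk, Linnell, Schick and \.Zuk \cite{GLSZ00}.
\end{example}

The class $\cH$ enters only through Proposition~\ref{prop:class}.
By Proposition~\ref{prop:graph}, Theorem~\ref{thm:main} holds for all Kronecker vertex groups.
We do not know whether every group with a discrete rank group is a Kronecker group.
A positive answer would show that the strong Atiyah conjecture is preserved by all graphs of groups with $\lcm(G)<\infty$.

\end{document}
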